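\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}
\title{On the triangle inequality for the Green's function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on a nonparabolic manifold of dimension $m$ with nonnegative
Ricci curvature, the power $G^{1/(2-m)}$ of the Green's function is a metric.
This follows from a sharp three point inequality for the heat kernel, whose
infinitesimal form is the differential Harnack inequality of Perelman and Ni.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $M$ is a complete connected Riemannian manifold of dimension $m$,
with distance $d$. Suppose that $Ric\geq -(m-1)K$ on $B_p(2R)$, $K\geq 0$, and
that $f$ is positive and harmonic there. The estimate of Cheng and Yau
\cite{CY}, as refined by Li and Wang \cite{LW} and by Munteanu \cite{M}, reads
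\begin{equation*}
\sup_{B_p(R)}|\nabla \log f|\leq (m-1)\sqrt K+\frac{C_1}{R}
\exp (-C_2\sqrt K R).
\end{equation*}
Integrated along a geodesic, it compares the values of $f$ at two points. This
is how a lower bound for the Green's function is obtained in \cite{M}. When
$K=0$ only the term $C_1/R$ remains, and the resulting Harnack inequality does
not have the Euclidean constants. These were reached on surfaces by Xu
\cite{X}; see \cite{HY} for what is known in higher dimensions.

For the Green's function itself there is a sharp gradient estimate in every
dimension. Assume that $Ric\geq 0$ and that $M$ is nonparabolic, so that
$m\geq 3$. Let $G$ be the minimal positive Green's function, and put
\begin{equation*}
b(x,y)=\left( (m-2)\,|\mathbb S^{m-1}|\,G(x,y)\right) ^{\frac{1}{2-m}},
\qquad b(x,x)=0.
\end{equation*}
On $\mathbb R^m$ this is $|x-y|$, and in general $b\leq d$. Colding \cite{C}
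proved that $|\nabla b(x,\cdot )|\leq 1$; see \cite{HP} for the extension to
singular spaces. Integration along a geodesic gives
\begin{equation}
b(x,z)\leq b(x,y)+d(y,z).  \label{colding}
\end{equation}
However, $b$ may be much smaller than $d$, and then (\ref{colding}) says
little. The estimates of Li and Yau \cite{LY} give instead
\begin{equation}
b(x,z)\leq C(m)\left( b(x,y)+b(y,z)\right) .  \label{quasi}
\end{equation}
This is the 3G inequality of potential theory, see e.g. \cite{GSV}. Bru\`e and
Semola \cite{BS} proved it on $RCD(0,N)$ spaces, and made the quasi-metric
$1/G$ a main tool in their proof that these spaces have constant dimension.
Our first result contains both (\ref{colding}) and (\ref{quasi}): the constant
in (\ref{quasi}) is one.

\begin{theorem}
\label{T1}Let $M$ be a complete nonparabolic manifold with $Ric\geq 0$. Then
$b$ is a metric on $M$, that is,
\begin{equation*}
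b(x,z)\leq b(x,y)+b(y,z)\qquad \text{for all }x,y,z\in M.
\end{equation*}
If equality holds for one triple with $y\neq x$ and $y\neq z$, then $M$ is
isometric to $\mathbb R^m$.
\end{theorem}

Theorem \ref{T1} comes from an inequality for the heat kernel $H_t(x,y)$, which
holds on compact and parabolic manifolds as well. Set
\begin{equation*}
Q_t(x,y)=(4\pi t)^{m/2}H_t(x,y),
\end{equation*}
so that $Q_t(x,y)=\exp (-|x-y|^2/4t)$ on $\mathbb R^m$.

\begin{theorem}
\label{T2}Let $M$ be a complete manifold with $Ric\geq 0$. For all
$x,y,z\in M$ and $\sigma _1,\sigma _2>0$, with $\sigma =\sigma _1+\sigma _2$,
\begin{equation}
Q_{\sigma ^2}(x,z)^{\sigma }\geq Q_{\sigma _1^2}(x,y)^{\sigma _1}\,
Q_{\sigma _2^2}(y,z)^{\sigma _2}.  \label{main}
\end{equation}
Equality holds if and only if $M$ is isometric to $\mathbb R^m$ and
$\sigma y=\sigma _2x+\sigma _1z$. Conversely, a complete manifold on which
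(\ref{main}) always holds has $Ric\geq 0$.
\end{theorem}

To compare with known results, write $Q_t(x,\cdot )=e^{-f(\cdot ,t)}$ and bound
the last factor of (\ref{main}) by the theorem of Cheeger and Yau \cite{ChY},
$Q_t\geq \exp (-d^2/4t)$. This gives
\begin{equation*}
\sigma f(z,\sigma ^2)\leq \sigma _1f(y,\sigma _1^2)+\frac{d(y,z)^2}{4\sigma _2}.
\end{equation*}
Taking $z=\exp _y(2\sigma _1\sigma _2\nabla f)$ and letting $\sigma _2\to 0$, we
get
\begin{equation*}
t\left( 2\Delta f-|\nabla f|^2\right) +f-m\leq 0,
\end{equation*}
which is Ni's version \cite{N} of Perelman's differential Harnack inequality
\cite{P}. Thus the sharp inequalities of Colding and of Perelman and Ni are the
infinitesimal cases of Theorems \ref{T1} and \ref{T2}. In Corollary \ref{C1} we
deduce a Harnack inequality for potentials with exactly the Euclidean
constants, and Corollary \ref{C2} treats the powers of the Laplacian.

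Integrating a pointwise gradient bound brings in the length of a curve, so we
argue differently. We write $-\log Q$ as the action of the Brownian bridge,
whose Lagrangian is a kinetic energy plus Perelman's $\mathcal W$-entropy. We
then join a bridge from $x$ to $y$ with a bridge from $y$ to $z$, and run the
heat flow on each of their marginals for a suitable time. The result is a
competitor from $x$ to $z$, and neither term of the Lagrangian has increased.

Several ingredients are borrowed. The action is a rearrangement of the
dynamical formulation of the Schr\"odinger problem, see \cite{GT} and the
references there. Deforming a curve of measures by the heat flow, for a time
given by a tent function, is a device of \cite{BM,MTV}, used there for small
noise limits and for convexity of the entropy. The monotonicity of $\mathcal W$
is due to Perelman and Ni. The passage from Theorem \ref{T2} to Theorem \ref{T1}
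follows the one dimensional transport proof of inequalities of
Pr\'ekopa--Leindler type, cf. \cite{BrL}.

\section{Proof of the results}

We assume $Ric\geq 0$ unless otherwise stated. We denote by $P_h$ the heat
semigroup and by $V_x(R)$ the volume of $B_x(R)$. Integrals without limits are
taken over $M$. Three known estimates will be used. By \cite{LY},
$\int H_t(x,\cdot )=1$ and
\begin{equation}
\frac{e^{-d(x,y)^2/3t}}{C\,V_x(\sqrt t)}\leq H_t(x,y)\leq
\frac{C\,e^{-d(x,y)^2/5t}}{V_x(\sqrt t)},\qquad
\Delta \log H_t(x,\cdot )\geq -\frac{m}{2t}.  \label{LY}
\end{equation}
In particular, $\int d(x,\cdot )^2H_t(x,\cdot )\leq Ct$. By \cite{H,K}, a
solution $0<v\leq A$ of the heat equation on $M\times [0,t]$ satisfies
\begin{equation}
t\,|\nabla \log v|^2\leq \log (A/v).  \label{Ham}
\end{equation}
By \cite{BL,W}, for $\varphi \in C_c^\infty (M)$ and $h>0$,
\begin{equation}
|\nabla P_h\varphi |^2+\frac{2h}{m}(\Delta P_h\varphi )^2\leq
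P_h|\nabla \varphi |^2.  \label{BL}
\end{equation}

Fix $o\in M$ and let $r=d(o,\cdot )$. We call a smooth probability density
$\rho $ \emph{tame} if for some $C$
\begin{equation*}
C^{-1}e^{-Cr^2}\leq \rho \leq Ce^{-r^2/C},\qquad
|\nabla \log \rho |\leq C(1+r).
\end{equation*}
A family $\rho _s$ is tame if $C$ is locally uniform in $s$ and the functions
$\rho ,\partial _s\rho ,\nabla \rho ,\Delta \rho $ are continuous in all
variables. By (\ref{LY}) and (\ref{Ham}), the family $H_t(x,\cdot )$, $t>0$, is
tame. A tame $\rho $ lies between constant multiples of $H_{t'}(o,\cdot )$ and
$H_{t''}(o,\cdot )$ for suitable $t',t''$. Hence $P_h\rho $ has two-sided
Gaussian bounds, uniformly for bounded $h\geq 0$, and by (\ref{Ham}) it is a tame
family for $h>0$.

We integrate by parts with cut-off functions $\chi _R\in C_c^\infty (M)$, where
$0\leq \chi _R\leq 1$, $\chi _R=1$ on $B_o(R)$ and $|\nabla \chi _R|\leq 1$. The
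terms containing $\nabla \chi _R$ will be bounded by a polynomial in $r$ times
$e^{-r^2/C}$. Since $V_o(R)\leq CR^m$, they disappear as $R\to \infty $, locally
uniformly in the parameter.

For a tame $\rho $ and $\tau >0$ define
\begin{gather*}
E(\rho )=\int \rho \log \rho ,\qquad I(\rho )=\int \rho |\nabla \log \rho |^2,\\
\mathcal W(\rho ,\tau )=\tau I(\rho )-E(\rho )-\frac m2\log (4\pi \tau )-m.
\end{gather*}
The first lemma is the monotonicity of Perelman and Ni. We include a proof
because we need its equality case.

\begin{lemma}
\label{L1}If $\rho $ is tame and $\tau ,h>0$, then
$\mathcal W(P_h\rho ,\tau +h)\leq \mathcal W(\rho ,\tau )$. The inequality is
strict unless $I(\rho )=m/2\tau $.
\end{lemma}

\begin{proof}
Let $\nu =P_h\rho $ and $I_0=I(\rho )$. For $\varphi \in C_c^\infty (M)$ put
\begin{equation*}
X=\int \langle \nabla \varphi ,\nabla \nu \rangle
=-\int \rho \,\Delta P_h\varphi
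=\int \langle \nabla P_h\varphi ,\nabla \rho \rangle .
\end{equation*}
Then $X^2\leq \int \rho (\Delta P_h\varphi )^2$ and
$X^2\leq I_0\int \rho |\nabla P_h\varphi |^2$. By (\ref{BL}),
\begin{equation*}
(m+2hI_0)X^2\leq mI_0\int \nu |\nabla \varphi |^2.
\end{equation*}
Choosing $\varphi =\chi _R\log \nu $ and letting $R\to \infty $ gives
\begin{equation*}
I(P_h\rho )\leq J(h):=\frac{mI_0}{m+2hI_0}.
\end{equation*}
Moreover, $\frac{d}{dh}E(P_h\rho )=-I(P_h\rho )$ for $h>0$, and $E(P_h\rho )$ is
continuous at $h=0$ by dominated convergence. Hence
$\mathcal W(P_h\rho ,\tau +h)-\mathcal W(\rho ,\tau )\leq F(h)$, where
\begin{equation*}
F(h)=(\tau +h)J(h)-\tau I_0+\int _0^hJ-\frac m2\log \frac{\tau +h}{\tau }.
\end{equation*}
We have $F(0)=0$ and, as $J'=-2J^2/m$,
\begin{equation*}
F'(h)=-\frac{2(\tau +h)}{m}\left( J(h)-\frac{m}{2(\tau +h)}\right) ^2.
\end{equation*}
Both assertions follow.
\end{proof}

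Next we define the action. Fix $z\in M$ and $T>0$. For a tame family $\rho _s$,
defined on a subinterval of $(0,1)$, set
\begin{equation*}
\tau (s)=Ts(1-s),\qquad \ell _s=\log H_{T(1-s)}(z,\cdot ),\qquad
\psi _s=\ell _s-s\log \rho _s,
\end{equation*}
and, for $\varphi \in C_c^\infty (M)$,
\begin{align*}
\Psi (s)&=\int \psi _s\rho _s-\int _0^s\left( \frac m2\log (4\pi \tau (a))
+m\right) da,\\
\Lambda _s(\varphi )&=\int \varphi \left( \partial _s\rho _s-\tau '(s)\Delta
\rho _s\right) -T\int \rho _s|\nabla \varphi |^2.
\end{align*}

\begin{lemma}
\label{L2}For $s'<s''$ in the interval of definition,
\begin{equation}
\Psi (s'')-\Psi (s')=\lim _{R\to \infty }\int _{s'}^{s''}\Big(
\Lambda _s(\chi _R\psi _s)+\mathcal W(\rho _s,\tau (s))\Big) ds.  \label{id}
\end{equation}
Furthermore:

(i) If $\rho _s\leq CH_{Ts}(x,\cdot )$ for all small $s$, then
$\Psi (0+)=\log H_T(x,z)$.

(ii) If $\rho _s\leq CH_{T(1-s)}(z,\cdot )$ for all $s$ near $1$, and
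$\Vert \rho _s-H_{T(1-s)}(z,\cdot )\Vert _{L^1}\to 0$ as $s\to 1$, then
$\Psi (1-)=-\frac m2\log (4\pi T)$.
\end{lemma}

\begin{proof}
Write $\chi =\chi _R$ and $L=\nabla \log \rho $. We have
\begin{equation*}
\frac{d}{ds}\int \chi \psi \rho =\int \chi \psi \,\partial _s\rho
+\int \chi \rho \,\partial _s\ell -\int \chi \rho \log \rho
-s\frac{d}{ds}\int \chi \rho .
\end{equation*}
Since $\int \chi \rho \to 1$ uniformly on $[s',s'']$, the integral in $s$ of the
last term tends to zero, as one sees by integrating by parts in $s$. Next,
$\partial _s\ell =-T(\Delta \ell +|\nabla \ell |^2)$ and
$\nabla \ell =\nabla \psi +sL$. Therefore, with $o(1)$ uniform on $[s',s'']$,
\begin{align*}
\int \chi \rho \,\partial _s\ell
&=T\int \rho \left( \langle \nabla \ell ,L\rangle -|\nabla \ell |^2\right) +o(1)\\
&=T\int \rho \left( -|\nabla \psi |^2+(1-2s)\langle \nabla \psi ,L\rangle
+s(1-s)|L|^2\right) +o(1).
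\end{align*}
On the other hand,
\begin{equation*}
\int \chi \psi \,\partial _s\rho =\Lambda _s(\chi \psi )+T\int \rho
\left( |\nabla \psi |^2-(1-2s)\langle \nabla \psi ,L\rangle \right) +o(1).
\end{equation*}
The sum of these two expressions is $\Lambda _s(\chi \psi )+\tau I(\rho )+o(1)$.
This proves (\ref{id}).

For the limits, note that a probability density $\rho \leq CH_t(w,\cdot )$, with
$w$ fixed and $t\leq 1$, satisfies
\begin{equation}
-C\leq \int \rho \log H_1(w,\cdot )\leq E(\rho )\leq \log \sup \rho \leq
C(1+|\log t|),  \label{Ebound}
\end{equation}
by Jensen's inequality and (\ref{LY}).

In case (i), (\ref{Ebound}) gives $sE(\rho _s)\to 0$. Also
$\int \rho _s\,d(x,\cdot )^2\to 0$, while $\ell $ is continuous and
$|\ell _s|\leq C(1+r^2)$ for $0\leq s\leq 1/2$. So
$\int \ell _s\rho _s\to \ell _0(x)=\log H_T(x,z)$.

In case (ii), write $\rho _s=\eta _se^{\ell _s}$, so that $\eta _s\leq C$. Then
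\begin{equation*}
\int \psi _s\rho _s=(1-s)E(\rho _s)-\int \rho _s\log \eta _s.
\end{equation*}
The first term tends to zero by (\ref{Ebound}). So does the second, because
\begin{equation*}
0\leq \int \rho _s\log \eta _s\leq \int \rho _s(\eta _s-1)\leq
C\Vert \rho _s-e^{\ell _s}\Vert _{L^1}.
\end{equation*}
Finally, $\int _0^1\log (a(1-a))\,da=-2$, so the explicit integral in $\Psi $
tends to $\frac m2\log (4\pi T)$.
\end{proof}

The \emph{bridge} from $x$ to $z$ in time $T$ is the family of probability
densities
\begin{equation*}
\mu _s=\frac{H_{Ts}(x,\cdot )\,H_{T(1-s)}(z,\cdot )}{H_T(x,z)},\qquad 0<s<1.
\end{equation*}
It is tame. Each factor is a smooth curve in $L^2$, so $\mu _s$ is a smooth curve
in $L^1$. The factor $H_{T(1-s)}(z,\cdot )$ stays bounded as $s\to 0$. As
$s\to 1$, the function $H_{Ts}(x,\cdot )/H_T(x,z)$ stays bounded and is close to
$1$ near $z$. Hence $\mu _s$ satisfies the hypotheses of (i) and (ii).

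Let $\psi _s$ be associated with $\mu _s$, and put
$\lambda =\log H_{Ts}(x,\cdot )$. Then
\begin{equation*}
\partial _s\mu =T\,\mathrm{div}\big( \mu (\nabla \lambda -\nabla \ell )\big) ,
\qquad \nabla \mu =\mu (\nabla \lambda +\nabla \ell ),\qquad
\nabla \psi =(1-s)\nabla \ell -s\nabla \lambda .
\end{equation*}
If $\varphi $ is smooth and $\varphi ,\nabla \varphi ,\Delta \varphi $ are
bounded, it follows that
\begin{equation}
\int \varphi \,\partial _s\mu -\tau '(s)\int \mu \,\Delta \varphi
=2T\int \mu \langle \nabla \varphi ,\nabla \psi \rangle .  \label{cont}
\end{equation}
Thus, for the bridge, $\Lambda _s(\chi _R\psi _s)$ converges locally uniformly to
the kinetic energy
\begin{equation*}
\mathcal K(s)=T\int \mu _s|\nabla \psi _s|^2.
\end{equation*}
Lemma \ref{L2} now gives the representation
\begin{equation}
-\log Q_T(x,z)=\int _0^1\Big( \mathcal K(s)+\mathcal W(\mu _s,\tau (s))\Big) ds,
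\label{rep}
\end{equation}
where the integral is understood as an improper one.

\begin{proof}[Proof of Theorem \ref{T2}]
Put $T=\sigma ^2$, $\alpha _i=\sigma _i/\sigma $ and
$T_i=\sigma _i^2=\alpha _i^2T$. Let $\mu _u^1$ be the bridge from $x$ to $y$ in
time $T_1$, and $\mu _u^2$ the bridge from $y$ to $z$ in time $T_2$. Denote by
$\tau _i(u)=T_iu(1-u)$, $\psi _u^i$ and $\mathcal K_i(u)$ the quantities
associated with them.

For $0<s<\alpha _1$ let $i=1$ and $u=s/\alpha _1$. For $\alpha _1<s<1$ let $i=2$
and $u=(s-\alpha _1)/\alpha _2$. Define
\begin{equation*}
h(s)=\tau (s)-\tau _i(u)=
\begin{cases}
\alpha _2Ts, & 0<s<\alpha _1,\\
\alpha _1T(1-s), & \alpha _1<s<1,
\end{cases}
\qquad \nu _s=P_{h(s)}\mu _u^i.
\end{equation*}
By interior estimates for the heat equation, $P_h$ maps $L^1$ continuously into
$C_{loc}^\infty $ and depends smoothly on $h>0$. Together with the remarks on
tame densities, this shows that $\nu _s$ is a tame family on each of the two
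intervals. We apply Lemma \ref{L2} to it. From now on $\Psi $ and $\Lambda _s$
refer to $\nu _s$, the point $z$ and the time $T$.

\smallskip
\emph{Step 1: the kinetic energy.} Let $\varphi \in C_c^\infty (M)$. We
differentiate $\int \varphi \nu _s=\int (P_{h(s)}\varphi )\mu _u^i$ and apply
(\ref{cont}) to $\mu ^i$ and $P_h\varphi $. Since
$h'(s)+\tau _i'(u)/\alpha _i=\tau '(s)$ and
$\int \mu _u^i\,\Delta P_h\varphi =\int \varphi \,\Delta \nu _s$, we obtain
\begin{equation*}
\int \varphi \left( \partial _s\nu _s-\tau '(s)\Delta \nu _s\right)
=\frac{2T_i}{\alpha _i}\int \mu _u^i\langle \nabla P_h\varphi ,
\nabla \psi _u^i\rangle .
\end{equation*}
Now $T_i/\alpha _i=\sqrt{TT_i}$. So, by (\ref{BL}), the right hand side is at most
\begin{equation*}
T\int \mu _u^i|\nabla P_h\varphi |^2+T_i\int \mu _u^i|\nabla \psi _u^i|^2
\leq T\int \nu _s|\nabla \varphi |^2+\mathcal K_i(u).
\end{equation*}
In other words,
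\begin{equation}
\Lambda _s(\varphi )\leq \mathcal K_i(u)\qquad \text{for all }
\varphi \in C_c^\infty (M).  \label{kin}
\end{equation}

\emph{Step 2: the entropy.} Since $\tau (s)=\tau _i(u)+h(s)$, Lemma \ref{L1} gives
\begin{equation}
\delta (s):=\mathcal W(\mu _u^i,\tau _i(u))-\mathcal W(\nu _s,\tau (s))\geq 0.
\label{ent}
\end{equation}
The function $\delta $ is continuous on each of the two intervals.

\smallskip
\emph{Step 3: the endpoints and the junction.} For small $s$ we have
$\mu _u^1\leq CH_{T_1u}(x,\cdot )$ and $T_1u+h(s)=Ts$. Hence
$\nu _s\leq CH_{Ts}(x,\cdot )$, and (i) applies.

For $s$ near $1$ we have $T_2(1-u)+h(s)=T(1-s)$, so that
\begin{equation*}
H_{T(1-s)}(z,\cdot )=P_{h(s)}H_{T_2(1-u)}(z,\cdot ).
\end{equation*}
The operator $P_h$ preserves order and is a contraction of $L^1$. Therefore
$\nu _s$ inherits the hypotheses of (ii) from $\mu _u^2$. We conclude that
\begin{equation}
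\Psi (1-)-\Psi (0+)=-\log Q_T(x,z).  \label{ends}
\end{equation}

As $s\to \alpha _1$ from either side, $\mu _u^i\leq CH_\varepsilon (y,\cdot )$ with
$\varepsilon \to 0$, and $h(s)\to \alpha _1\alpha _2T>0$. Thus $\nu _s$ converges
pointwise to $H_{\alpha _1\alpha _2T}(y,\cdot )$, and $\nu _s\leq Ce^{-r^2/C}$ with
a fixed $C$. Using $|\nu _s\log \nu _s|\leq C\sqrt{\nu _s}$ and
$|\ell _s|\leq C(1+r^2)$, dominated convergence shows that $\Psi (\alpha _1-)$ and
$\Psi (\alpha _1+)$ are finite and equal.

\smallskip
\emph{Step 4: conclusion.} By (\ref{id}), (\ref{kin}) and (\ref{ent}), on any
compact subinterval $[s',s'']$ of either interval,
\begin{equation*}
\Psi (s'')-\Psi (s')+\int _{s'}^{s''}\delta \,ds\leq \int _{s'}^{s''}
\Big( \mathcal K_i(u)+\mathcal W(\mu _u^i,\tau _i(u))\Big) ds.
\end{equation*}
We let $[s',s'']$ exhaust each interval, use $ds=\alpha _i\,du$ and (\ref{rep}) on
the right, and add. By Step 3,
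\begin{equation}
-\log Q_T(x,z)+\int _0^1\delta \,ds\leq -\alpha _1\log Q_{T_1}(x,y)
-\alpha _2\log Q_{T_2}(y,z).  \label{final}
\end{equation}
Multiplying by $\sigma $ proves (\ref{main}).

\smallskip
Suppose now that equality holds in (\ref{main}). Then $\delta =0$ by
(\ref{final}), and Lemma \ref{L1} gives $I(\mu _u^1)=m/2\tau _1(u)$ for all
$0<u<1$. By (\ref{LY}),
\begin{equation*}
\Delta \log \mu _u^1\geq -\frac{m}{2T_1u}-\frac{m}{2T_1(1-u)}
=-\frac{m}{2\tau _1(u)},
\end{equation*}
whereas
\begin{equation*}
\lim _{R\to \infty }\int \chi _R\,\mu _u^1\left( \Delta \log \mu _u^1
+\frac{m}{2\tau _1(u)}\right) =\frac{m}{2\tau _1(u)}-I(\mu _u^1)=0.
\end{equation*}
So the Li--Yau inequality is an equality for both factors of $\mu _u^1$. In
particular, $v=-\log H_t(x,\cdot )$ satisfies $\Delta v=m/2t$ on
$M\times (0,T_1)$. Applying $\Delta $ to $\partial _tv=\Delta v-|\nabla v|^2$, the
Bochner formula yields
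\begin{equation*}
|\nabla ^2v|^2+Ric(\nabla v,\nabla v)=\frac{m}{4t^2}=\frac{(\Delta v)^2}{m}.
\end{equation*}
Hence $\nabla ^2v=g/2t$, and $M$ is isometric to $\mathbb R^m$ by \cite{T}. There
(\ref{main}) becomes
\begin{equation*}
\frac{|x-z|^2}{\sigma }\leq \frac{|x-y|^2}{\sigma _1}+\frac{|y-z|^2}{\sigma _2},
\end{equation*}
with equality exactly when $(y-x)/\sigma _1=(z-y)/\sigma _2$.

For the converse, let $M$ be any complete manifold on which (\ref{main}) holds.
For nearby points $x,y$ we have, see \cite{Mo},
\begin{equation*}
\lim _{t\to 0}Q_t(x,y)\,e^{d(x,y)^2/4t}=\Theta (x,y)^{-1/2},
\end{equation*}
where $\Theta (x,\exp _x\xi )=1-\frac 16Ric(\xi ,\xi )+O(|\xi |^3)$ is the volume
density in normal coordinates. Let $\gamma $ be a unit speed geodesic, and take
$x=\gamma (-\varepsilon )$, $y=\gamma (0)$, $z=\gamma (\varepsilon )$ and
$\sigma _1=\sigma _2\to 0$. The Gaussian factors in (\ref{main}) cancel, and we are
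left with $\Theta (x,z)^2\leq \Theta (x,y)\Theta (y,z)$. This says
\begin{equation*}
1-\tfrac 43\varepsilon ^2Ric(\gamma '(0),\gamma '(0))\leq
1-\tfrac 13\varepsilon ^2Ric(\gamma '(0),\gamma '(0))+O(\varepsilon ^3),
\end{equation*}
so $Ric\geq 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
For $k>0$ define $b_k$ by
\begin{equation}
b_k(x,y)^{-k}=c_k\int _0^\infty Q_{\sigma ^2}(x,y)\,\sigma ^{-k-1}d\sigma ,
\qquad c_k=\frac{2^{1-k}}{\Gamma (k/2)}.  \label{bk}
\end{equation}
The constant is chosen so that $b_k=d$ on $\mathbb R^m$. The integral diverges for
$x=y$, so $b_k(x,x)=0$. Since $G=\int _0^\infty H_t\,dt$, we have $b=b_{m-2}$. We
prove the triangle inequality for any $k$ such that (\ref{bk}) converges off the
diagonal. Symmetry and positivity are clear.

We may assume that $x,y,z$ are distinct. Let $a_1=b_k(x,y)$ and $a_2=b_k(y,z)$.
For $0<v<1$ define $\sigma _1(v)$ and $\sigma _2(v)$ by
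\begin{equation*}
c_k\int _0^{\sigma _1(v)}Q_{a^2}(x,y)\frac{da}{a^{k+1}}=v\,a_1^{-k},\qquad
c_k\int _0^{\sigma _2(v)}Q_{a^2}(y,z)\frac{da}{a^{k+1}}=v\,a_2^{-k}.
\end{equation*}
These functions and their sum $\sigma (v)$ are increasing diffeomorphisms from
$(0,1)$ onto $(0,\infty )$. Write $q_1=Q_{\sigma _1^2}(x,y)$,
$q_2=Q_{\sigma _2^2}(y,z)$ and $\alpha _i=\sigma _i/\sigma $, all of which depend on
$v$. Differentiation gives $c_k\sigma _i'=a_i^{-k}\sigma _i^{k+1}/q_i$. By the
weighted arithmetic-geometric mean inequality,
\begin{equation*}
\frac{c_k\sigma '}{\sigma ^{k+1}}=\sum _{i=1}^2\alpha _i\,
\frac{(\alpha _i/a_i)^k}{q_i}\geq
\frac{\left( (a_1/\alpha _1)^{\alpha _1}(a_2/\alpha _2)^{\alpha _2}\right) ^{-k}}
{q_1^{\alpha _1}q_2^{\alpha _2}}.
\end{equation*}
The same inequality gives
$(a_1/\alpha _1)^{\alpha _1}(a_2/\alpha _2)^{\alpha _2}\leq a_1+a_2$, and Theorem
\ref{T2} gives $q_1^{\alpha _1}q_2^{\alpha _2}\leq Q_{\sigma ^2}(x,z)$. Therefore
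\begin{equation*}
b_k(x,z)^{-k}=\int _0^1Q_{\sigma (v)^2}(x,z)\,
\frac{c_k\sigma '(v)}{\sigma (v)^{k+1}}\,dv\geq (a_1+a_2)^{-k}.
\end{equation*}
This is the triangle inequality. If it is an equality, then so is (\ref{main})
for $\sigma _1(v),\sigma _2(v)$ and every $v$, and $M$ is Euclidean.
\end{proof}

We can now state the sharp Harnack and 3G inequalities. As $b\leq d$, the
inequality $b(p,x)\leq \theta R$ below holds in particular when
$d(p,x)\leq \theta R$.

\begin{corollary}
\label{C1}Let $M$ be complete and nonparabolic with $Ric\geq 0$. Let $f$ be a
positive superharmonic function on $M$ which is harmonic on
$\{b(p,\cdot )<R\}$. If $b(p,x)\leq \theta R$ with $\theta <1$, then
\begin{equation*}
(1+\theta )^{2-m}f(p)\leq f(x)\leq (1-\theta )^{2-m}f(p).
\end{equation*}
Moreover, for all distinct $x,y,z\in M$,
\begin{equation*}
\frac{G(x,y)\,G(y,z)}{G(x,z)}\leq 2^{m-3}\left( G(x,y)+G(y,z)\right) .
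\end{equation*}
\end{corollary}

\begin{proof}
By the Riesz decomposition, $f=f_0+\int G(\cdot ,\xi )\,d\omega (\xi )$, where
$f_0\geq 0$ is harmonic on $M$ and $\omega $ is a positive measure supported in
$\{b(p,\cdot )\geq R\}$. The Cheng--Yau estimate shows that $f_0$ is constant. For
$\xi $ in the support of $\omega $, Theorem \ref{T1} gives
\begin{equation*}
(1-\theta )\,b(p,\xi )\leq b(x,\xi )\leq (1+\theta )\,b(p,\xi ).
\end{equation*}
We raise this to the power $2-m$ and integrate in $\xi $. The second assertion
follows from Theorem \ref{T1} and
$(a_1+a_2)^{m-2}\leq 2^{m-3}(a_1^{m-2}+a_2^{m-2})$.
\end{proof}

Up to a constant factor, $b_k^{-k}$ is the Green's function of
$(-\Delta )^{(m-k)/2}$ when $k<m$, and the singular kernel of the fractional
Laplacian $(-\Delta )^{(k-m)/2}$ when $m<k<m+2$. So the triangle inequality and
Colding's gradient estimate extend to all of these kernels.

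\begin{corollary}
\label{C2}Let $M$ be complete with $Ric\geq 0$, and let $k>0$ satisfy
$\int _1^\infty \sigma ^{m-k-1}V_o(\sigma )^{-1}d\sigma <\infty $, as is always the
case for $k>m$. Then $b_k$ is a metric on $M$ and $b_k\leq d$. In particular,
$b_k(x,\cdot )$ is $1$-Lipschitz.
\end{corollary}

\begin{proof}
By (\ref{LY}), the hypothesis makes (\ref{bk}) converge off the diagonal, so the
proof of Theorem \ref{T1} applies. The bound $b_k\leq d$ follows from
$Q_t\geq \exp (-d^2/4t)$.
\end{proof}

We close with three examples. On $\mathbb R^m$ both Harnack bounds in Corollary
\ref{C1} are attained by $f=G(\cdot ,\xi )$ with $|\xi -p|=R$, at points $x$ on the
line through $p$ and $\xi $. The 3G inequality is an equality when $y$ is the
midpoint of $x$ and $z$. So none of these constants can be improved. Note that
Corollary \ref{C1} requires $f$ to be superharmonic on all of $M$; we make no
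claim about functions defined only on a ball.

On the flat manifold $\mathbb R^3\times \mathbb T^{m-3}$, with $m\geq 4$, the
function $b$ is comparable to $d^{1/(m-2)}$ at large distances. There
(\ref{colding}) loses a power of the distance, while Theorem \ref{T1} has the
correct order.

Finally, on $\mathbb H^m$ with $m\geq 3$, the Green's function is comparable to
$e^{-(m-1)d}$ for $d\geq 1$. If $y$ is the midpoint of $x$ and $z$, then
$b(x,z)/(b(x,y)+b(y,z))\to \infty $ as $d(x,z)\to \infty $. Thus under a negative
lower bound for the Ricci curvature even (\ref{quasi}) can fail.

\begin{thebibliography}{MTV}

\bibitem[BL]{BL} D. Bakry and M. Ledoux, A logarithmic Sobolev form of the
Li--Yau parabolic inequality, Rev. Mat. Iberoam. 22 (2006), 683--702.

\bibitem[BM]{BM} A. Baradat and L. Monsaingeon, Small noise limit and convexity
for generalized incompressible flows, Schr\"odinger problems, and optimal
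transport, Arch. Ration. Mech. Anal. 235 (2020), 1357--1403.

\bibitem[BrL]{BrL} H. J. Brascamp and E. H. Lieb, On extensions of the
Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for
log concave functions, and with an application to the diffusion equation,
J. Funct. Anal. 22 (1976), 366--389.

\bibitem[BS]{BS} E. Bru\`e and D. Semola, Constancy of the dimension for
$RCD(K,N)$ spaces via regularity of Lagrangian flows, Comm. Pure Appl. Math. 73
(2020), 1141--1204.

\bibitem[ChY]{ChY} J. Cheeger and S.-T. Yau, A lower bound for the heat kernel,
Comm. Pure Appl. Math. 34 (1981), 465--480.

\bibitem[CY]{CY} S. Y. Cheng and S.-T. Yau, Differential equations on Riemannian
manifolds and their geometric applications, Comm. Pure Appl. Math. 28 (1975),
333--354.

\bibitem[C]{C} T. H. Colding, New monotonicity formulas for Ricci curvature and
applications. I, Acta Math. 209 (2012), 229--263.

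\bibitem[GT]{GT} N. Gigli and L. Tamanini, Benamou--Brenier and duality formulas
for the entropic cost on $RCD^*(K,N)$ spaces, Probab. Theory Related Fields 176
(2020), 1--34.

\bibitem[GSV]{GSV} A. Grigor'yan, Y. Sun and I. Verbitsky, Superlinear elliptic
inequalities on manifolds, J. Funct. Anal. 278 (2020), 108444.

\bibitem[H]{H} R. S. Hamilton, A matrix Harnack estimate for the heat equation,
Comm. Anal. Geom. 1 (1993), 113--126.

\bibitem[HP]{HP} S. Honda and Y. Peng, Sharp gradient estimate, rigidity and
almost rigidity of Green functions on non-parabolic $RCD(0,N)$ spaces,
arXiv:2308.03974.

\bibitem[HY]{HY} Q. Hu and C. Yu, Some aspects of Cheng--Yau gradient estimates,
arXiv:2511.19042.

\bibitem[K]{K} B. Kotschwar, Hamilton's gradient estimate for the heat kernel on
complete manifolds, Proc. Amer. Math. Soc. 135 (2007), 3013--3019.

\bibitem[LW]{LW} P. Li and J. Wang, Complete manifolds with positive spectrum,
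II, J. Differential Geom. 62 (2002), 143--162.

\bibitem[LY]{LY} P. Li and S.-T. Yau, On the parabolic kernel of the
Schr\"odinger operator, Acta Math. 156 (1986), 153--201.

\bibitem[Mo]{Mo} S. A. Molchanov, Diffusion processes and Riemannian geometry,
Russian Math. Surveys 30 (1975), 1--63.

\bibitem[MTV]{MTV} L. Monsaingeon, L. Tamanini and D. Vorotnikov, The dynamical
Schr\"odinger problem in abstract metric spaces, arXiv:2012.12005.

\bibitem[M]{M} O. Munteanu, On the gradient estimate of Cheng and Yau,
arXiv:1106.3560.

\bibitem[N]{N} L. Ni, The entropy formula for linear heat equation, J. Geom.
Anal. 14 (2004), 87--100.

\bibitem[P]{P} G. Perelman, The entropy formula for the Ricci flow and its
geometric applications, arXiv:math/0211159.

\bibitem[T]{T} Y. Tashiro, Complete Riemannian manifolds and some vector fields,
Trans. Amer. Math. Soc. 117 (1965), 251--275.

\bibitem[W]{W} F.-Y. Wang, Equivalent semigroup properties for the
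curvature-dimension condition, Bull. Sci. Math. 135 (2011), 803--815.

\bibitem[X]{X} G. Xu, The growth rate of harmonic functions, arXiv:1912.02627.

\end{thebibliography}

\end{document}
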